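\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dias}{dias}
\DeclareMathOperator{\scg}{scg}
\DeclareMathOperator{\length}{length}
\newcommand{\cf}{{\it cf.}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[A global diastolic inequality on the two-sphere]{A global diastolic inequality on the two-sphere and the length of the shortest closed geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

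\begin{document}

\begin{abstract}
F.~Balacheff and S.~Sabourau proved that the square of the diastole of a two-sphere is at most $2\sqrt{3}$ times its area when the metric is close to the Calabi-Croke metric. We show that the inequality holds for all Riemannian metrics with the constant~$8$. In particular, every Riemannian two-sphere of area~$A$ carries a closed geodesic of length at most $2\sqrt{2A}$, which is half of R.~Rotman's bound. The conjectured constant $2\sqrt{3}$ is not reached. We also bound all the $p$-widths of a closed surface in terms of its area and its conformal eigenvalues.
\end{abstract}

\maketitle

\section{Introduction}

Let $\scg(S^2)$ be the least length of a nontrivial closed geodesic on a Riemannian two-sphere. In~\cite{cro88}, C.~Croke established the curvature-free bound
\begin{equation} \label{eq:cro}
\area(S^2) \geq \frac{1}{C} \, \scg(S^2)^2
\end{equation}
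with $C=31^2$. The constant was lowered in \cite{NR02} and~\cite{sab04}, and then by R.~Rotman~\cite{rot06}, whose value $C=32$ is, to our knowledge, the best one so far. E.~Calabi and C.~Croke conjectured that the optimal value is $C=2\sqrt{3}$. This is the value for the double of a flat equilateral triangle, known as the Calabi-Croke sphere.

The conjecture is known in special situations. For sufficiently pinched positively curved metrics, one can even take $C=\pi$, \cf~\cite{ABHS}. Near the Calabi-Croke sphere, F.~Balacheff~\cite{bal} and S.~Sabourau~\cite[Theorem~1.1]{sab10} obtained
\begin{equation} \label{eq:local}
\area(S^2) \geq \frac{1}{2\sqrt{3}} \, \dias_{\ZZ}(S^2)^2.
\end{equation}
Here $\dias_{\ZZ}$ is the diastole over the one-cycle space, a minimax value which bounds $\scg$ from above, \cf~Section~\ref{sec:dias}. For arbitrary metrics, a diastolic inequality was first proved by the same two authors~\cite{BS}. The best constant we know of is due to Y.~Liokumovich~\cite{lio14}, with $52^2$ in place of~$2\sqrt{3}$. \\

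Our purpose is to remove the closeness assumption from~\eqref{eq:local} at a small cost in the constant.

\begin{theorem} \label{theo:main}
Every Riemannian two-sphere, smooth or with conical singularities, satisfies
$$
\area(S^2) \geq \frac{1}{8} \, \dias_{\ZZ}(S^2)^2.
$$
In particular, the inequality~\eqref{eq:cro} holds with $C=8$ for every smooth metric.
\end{theorem}

On a sphere of unit area, the upper bound is $2\sqrt{2} \approx 2.83$. It replaces $4\sqrt{2} \approx 5.66$ for the shortest closed geodesic and $52$ for the diastole. The conjectured bound is $12^{1/4} \approx 1.86$. We do not prove the conjecture, \cf~Remark~\ref{rem:gap}. \\

The proof combines three ingredients:
\begin{enumerate}
\item the mountain pass value $c(\eps)$ of an Allen-Cahn energy, which controls the diastole when $\eps$ is small and is controlled by the area when $\eps$ is large;
\item a choice of potential, modeled on the Gaussian isoperimetric profile, for which the derivative of the energy with respect to~$\eps$ appears in the second variation;
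\item J.~Hersch's conformal test functions~\cite{her70}, which then bound $c'(\eps)$ from below independently of the metric.
\end{enumerate}

The Allen-Cahn minimax theory is due to M.~Guaraco~\cite{gua18} and to P.~Gaspar and M.~Guaraco~\cite{GG18}. It was applied to closed geodesics by C.~Mantoulidis~\cite{man21}, and by O.~Chodosh and C.~Mantoulidis~\cite{CM23}, who take advantage of a special potential for another purpose. Differentiating a minimax value in a parameter goes back to M.~Struwe~\cite{str88}. In a spirit close to ours, F.~Marques and A.~Neves~\cite{MN12} use an index bound and Hersch's argument to estimate the derivative of the width of a three-manifold along the Ricci flow. The differential equation of the Gaussian profile is a basic tool in~\cite{bob97} and~\cite{BL96}. The new point here is the use of this equation in Proposition~\ref{prop:index}. \\

The method also applies to other surfaces and to multi-parameter families of one-cycles. For a closed connected Riemannian surface~$(M,g)$, let $\omega_p(M)$ be its $p$-width, \cf~\cite[Section~2.1]{CM23}, and let
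$$
\Lambda_p(M) = \sup_{g'} \, \lambda_p(M,g') \, \area(M,g')
$$
be its $p$-th conformal eigenvalue. The supremum is over the smooth metrics conformal to~$g$, and $0=\lambda_0 < \lambda_1 \leq \cdots$ are the Laplace eigenvalues.

\begin{theorem} \label{theo:p}
Every smooth closed connected Riemannian surface~$M$ satisfies
$$
\omega_p(M)^2 \leq \frac{\Lambda_p(M)}{\pi} \, \area(M)
$$
for all $p \geq 1$. In particular, $\omega_p(S^2)^2 \leq 8p \, \area(S^2)$. If $M$ is orientable of genus~$k$, then
$$
\dias_{\ZZ}(M)^2 \leq \frac{\Lambda_1(M)}{\pi} \, \area(M) \leq 8 \left\lfloor \frac{k+3}{2} \right\rfloor \area(M).
$$
\end{theorem}

For comparison, $\omega_p(M)^2$ is asymptotic to $\pi p \, \area(M)$ as $p$ goes to infinity, \cf~\cite{LMN18,CM23}. Bounds of the right order in~$p$, with large or unspecified constants, can be found in \cite{lio16} and~\cite{wan21}. In genus~$k$, the inequality of~\cite{BS} was improved in~\cite{GL17}, where the coefficient of the area is $220^2(k+1)$. \\

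Here is the plan of the article. In Section~\ref{sec:dias}, we recall the definition of the diastole and prove an interpolation lemma. The energies are introduced in Section~\ref{sec:energy} and compared with the diastole in Section~\ref{sec:compare}. The main estimates occupy Sections \ref{sec:index} and~\ref{sec:var}, and Theorem~\ref{theo:main} follows in Section~\ref{sec:proof}. Theorem~\ref{theo:p} is proved in Section~\ref{sec:gen}, and a Finsler version of Theorem~\ref{theo:main} in Section~\ref{sec:finsler}.

Unless otherwise stated, $M$ is a smooth closed connected Riemannian surface of area~$A$.

\section{Closed geodesics and the diastole} \label{sec:dias}

Suppose that $M$ is oriented, and let $\ZZ_1(M;\Z)$ be the space of integral one-cycles with the flat topology. By F.~Almgren~\cite{alm62}, the group $\pi_1(\ZZ_1(M;\Z),\{0\})$ is isomorphic to $H_2(M;\Z) \simeq \Z$. The diastole is
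$$
\dias_{\ZZ}(M) = \inf_{(z_t)} \, \sup_{0 \leq t \leq 1} \M(z_t),
$$
where $\M$ is the mass and the infimum is over the loops of one-cycles which represent a generator. By the work of J.~Pitts~\cite{pit74} and of E.~Calabi and J.~Cao~\cite{CC92}, every smooth Riemannian sphere satisfies
\begin{equation} \label{eq:scg}
\scg(S^2) \leq \dias_{\ZZ}(S^2),
\end{equation}
see also \cite[Section~2]{sab10} and \cite[Theorem~1.2]{CM23}.

\begin{definition}
A \emph{path of domains} is a family $(\Omega_t)_{0 \leq t \leq 1}$ of subsets of~$M$ of finite perimeter which is continuous for the distance $\area(\Omega \triangle \Omega')$. The perimeter of~$\Omega$ is denoted by~$|\partial \Omega|$.
\end{definition}

The oriented boundaries of a path of domains from~$\emptyset$ to~$M$ form a loop of one-cycles, which Almgren's isomorphism takes to the fundamental class. For such a path, we therefore have
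\begin{equation} \label{eq:path}
\dias_{\ZZ}(M) \leq \sup_t |\partial \Omega_t|.
\end{equation}

Interpolation statements such as the following one are classical in minimax theory. On a surface, the proof is short.

\begin{lemma} \label{lem:interp}
For every $\delta>0$, there exists $\eta>0$ with the following property. Any two open sets $\Omega, \Omega' \subset M$ with smooth boundaries and $\area(\Omega \triangle \Omega') \leq \eta$ are joined by a path of domains of perimeter at most $\max \{ |\partial \Omega|, |\partial \Omega'| \} + \delta$.
\end{lemma}

\begin{proof}
Fix $r$ less than the injectivity radius such that all the geodesic circles of radius at most~$r$ have length at most~$\delta/2$. Cover $M$ by $N$ balls $B(x_i,r/2)$ and set $\eta = \delta r/(8N)$.

By the coarea formula and Sard's theorem, there are radii $r_i \in (r/2,r)$ such that the circle~$C_i$ bounding $B_i=B(x_i,r_i)$ is transverse to $\partial \Omega$ and~$\partial \Omega'$, and
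$$
\length \big( C_i \cap (\Omega \triangle \Omega') \big) \leq \frac{4\eta}{r} = \frac{\delta}{2N}.
$$
The sets $D_i = B_i \setminus \bigcup_{j<i} B_j$ form a partition of~$M$. For $J \subset \{1,\dots,N\}$, let $\Omega_J$ be the set which agrees with~$\Omega'$ on $\bigcup_{i \in J} D_i$ and with~$\Omega$ elsewhere. Up to finitely many points, its boundary lies in the union of the sets $\partial \Omega' \cap D_i$ for $i \in J$, of the sets $\partial \Omega \cap D_i$ for $i \notin J$, and of all the sets $C_i \cap (\Omega \triangle \Omega')$. Thus,
$$
|\partial \Omega_J| \leq |\partial \Omega| + \sum_{i \in J} d_i + \frac{\delta}{2},
$$
where $d_i = \length(\partial \Omega' \cap D_i) - \length(\partial \Omega \cap D_i)$.

Start with $J=\emptyset$ and add the indices one at a time, beginning with those for which $d_i<0$. The partial sums decrease from~$0$ and then increase to $|\partial \Omega'| - |\partial \Omega|$. We obtain a finite sequence of sets from~$\Omega$ to~$\Omega'$, of perimeter at most $\max \{ |\partial \Omega|, |\partial \Omega'| \} + \delta/2$.

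Two consecutive sets $\Omega_J$ and $\Omega_{J \cup \{i\}}$ agree outside~$B_i$. We join them by the sets $\Omega_J \setminus B(x_i,\rho)$, with $\rho$ going from $0$ to~$r_i$, followed by the sets $\Omega_{J \cup \{i\}} \setminus B(x_i,\rho)$, with $\rho$ going back to~$0$. Removing the ball adds at most~$\delta/2$ to the perimeter.
\end{proof}

\section{A family of Allen-Cahn energies} \label{sec:energy}

Let $R_\infty = \sqrt{\pi/2}$. The Gaussian isoperimetric profile, normalized to have maximum one, is the even function~$I$ on $(-R_\infty,R_\infty)$ defined by
$$
I \left( \int_0^z e^{-s^2/2} \, ds \right) = e^{-z^2/2}, \qquad z \in \R.
$$
It satisfies
\begin{equation} \label{eq:I}
I I'' = -1, \qquad (I')^2 = -2 \log I, \qquad \int_{-R_\infty}^{R_\infty} I = \int_{\R} e^{-z^2} dz = \sqrt{\pi}.
\end{equation}
We would like to use $I^2/2$ as a double-well potential. Since this function is not~$C^2$ at the wells, we approximate it as follows. \\

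For an integer $n \geq 1$, let $P(s) = 1-(1-s^2)^n$. On $[0,1]$, we have
\begin{equation} \label{eq:P}
0 \leq P(s) \leq 1 \qquad \text{and} \qquad s^2 \, (1-P(s)) \leq \frac{s^2}{1+ns^2} \leq \frac{1}{n}.
\end{equation}
Let $f$ be the solution of
\begin{equation} \label{eq:f}
f'' = - \frac{P(f)}{f}, \qquad f(0)=1, \qquad f'(0)=0.
\end{equation}
As $P(s)/s$ is a polynomial, $f$ is real analytic. It is even, and strictly concave as long as it is positive. Hence, it decreases from $1$ to~$0$ on some interval~$[0,R]$, with $f'(R)<0$. For $n=1$, it is the cosine function.

\begin{lemma} \label{lem:f}
For every $n$, we have $R \geq R_\infty$, and $f \geq I$ on $(-R_\infty,R_\infty)$.
\end{lemma}

\begin{proof}
On $[0,R)$, the equation~\eqref{eq:f} integrates to
$$
(f')^2 = 2 \int_f^1 \frac{P(s)}{s} \, ds \leq -2 \log f.
$$
The time taken by~$f$ to descend from $1$ to a level $y \in (0,1)$ is therefore at least $\int_y^1 (-2 \log s)^{-1/2} ds$. By~\eqref{eq:I}, this integral is the time taken by~$I$.
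\end{proof}

Set $W=f^2/2$ on $[-R,R]$. Then $W'(R)=0$ and $W''(R)>0$. Extend $W$ to a smooth even function on~$\R$ with $W'>0$ on $(R,\infty)$ and $W'(u)=u$ for large~$u$.

\begin{definition}
For $\eps>0$ and $u \in H^1(M)$, let
$$
E_\eps(u) = \int_M \frac{\eps}{2} \, |\nabla u|^2 + \frac{1}{\eps} \, W(u).
$$
The \emph{mountain pass value} of~$E_\eps$ is
$$
c(\eps) = \inf_{(u_t)} \, \max_{0 \leq t \leq 1} E_\eps(u_t),
$$
where $(u_t)$ ranges over the continuous paths in~$H^1(M)$ from the constant function~$-R$ to the constant function~$R$.
\end{definition}

The objects $P$, $f$, $R$, $W$, $E_\eps$ and~$c$ all depend on~$n$. Since $f \leq 1$, the path of constant functions gives
\begin{equation} \label{eq:const}
c(\eps) \leq \frac{A}{2\eps}.
\end{equation}

The critical points of~$E_\eps$ are the smooth solutions of
\begin{equation} \label{eq:AC}
\eps^2 \Delta u = W'(u),
\end{equation}
where $\Delta = \operatorname{div} \nabla$. By the maximum principle and its strong form, a critical point is either one of the constants~$\pm R$ or satisfies $|u|<R$ everywhere. The \emph{index} of a quadratic form is the maximal dimension of a subspace on which it is negative definite. The index of a critical point~$u$ is that of the second variation
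$$
Q_u(\zeta) = \int_M \eps \, |\nabla \zeta|^2 + \frac{1}{\eps} \, W''(u) \, \zeta^2.
$$

\begin{lemma} \label{lem:mp}
The function~$c$ is positive and locally Lipschitz on $(0,\infty)$. For every~$\eps$, there is a critical point~$u$ of~$E_\eps$ of index at most one with $E_\eps(u)=c(\eps)$ and $|u|<R$.
\end{lemma}

\begin{proof}
Every path from $-R$ to~$R$ contains a function of mean zero. The energy is bounded away from zero on these functions. Otherwise, by the Poincar\'e inequality, a sequence of them with energy going to zero would converge to~$0$ in~$H^1(M)$, whereas $E_\eps(0)>0$. Thus $c(\eps)>0=E_\eps(\pm R)$. The Lipschitz property follows from $E_\eps \leq \max\{\eps/\eps', \eps'/\eps\} \, E_{\eps'}$.

The functional~$E_\eps$ is coercive and of class~$C^2$. For the scalar product $\eps \int_M (\nabla u \cdot \nabla v + uv)$, its gradient and its Hessians are compact perturbations of the identity. So it satisfies the Palais-Smale condition and its Hessians are Fredholm. For such a functional on a Hilbert space, a mountain pass value which exceeds the values at the two endpoints is attained at a critical point of index at most one, \cf~\cite{LS88}, \cite[Chapter~10]{gho93}, and~\cite{gua18} for the Allen-Cahn energy. Having positive energy, this critical point differs from~$\pm R$.
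\end{proof}

\section{Mountain pass value and diastole} \label{sec:compare}

The next result is a form of the lower bound in~\cite{gua18}, based on the classical coarea argument of L.~Modica and S.~Mortola, \cf~\cite{mod87}. We need it uniformly in~$n$. For $0<b<R_\infty$, let $\sigma_b = \int_{-b}^b I$.

\begin{proposition} \label{prop:compare}
Suppose that $M$ is oriented. Given $K>0$, $\delta>0$ and $b \in (0,R_\infty)$, there exists $\eps_*>0$, independent of~$n$, such that if $c(\eps)<K$ for some $\eps \leq \eps_*$, then
$$
\dias_{\ZZ}(M) \leq \frac{K}{\sigma_b} + \delta.
$$
\end{proposition}

\begin{proof}
Let $\eta$ be given by Lemma~\ref{lem:interp} and set $\eps_* = \eta \, I(b)^2/(8K)$. Take a path from $-R$ to~$R$ along which $E_\eps<K$. By subdividing it and using the density of smooth functions, we find smooth functions $u_0=-R, u_1, \dots, u_m=R$ with
$$
E_\eps(u_j)<K \qquad \text{and} \qquad \area \{ |u_{j+1}-u_j| > 2b \} \leq \frac{\eta}{2}.
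$$
By Lemma~\ref{lem:f}, we have $W \geq I^2/2$ on $[-b,b]$. It follows that
\begin{equation} \label{eq:thin}
\area \{ |u_j| \leq b \} \leq \frac{2 \eps K}{I(b)^2} \leq \frac{\eta}{4}.
\end{equation}
From the coarea formula and the inequality of arithmetic and geometric means, it also follows that
$$
\int_{-b}^b I(s) \, \length \{ u_j = s \} \, ds = \int_{\{|u_j|<b\}} I(u_j) \, |\nabla u_j| \leq E_\eps(u_j) < K.
$$
Hence, $u_j$ has a regular value $s_j \in (-b,b)$ such that $\Omega_j = \{ u_j > s_j \}$ has perimeter less than $K/\sigma_b$. As $R>b$, we have $\Omega_0=\emptyset$ and $\Omega_m=M$.

At a point of $\Omega_j \triangle \Omega_{j+1}$, either $|u_j| \leq b$, or $|u_{j+1}| \leq b$, or $|u_{j+1}-u_j|>2b$. By~\eqref{eq:thin}, this set has area at most~$\eta$. We join $\Omega_j$ to~$\Omega_{j+1}$ by Lemma~\ref{lem:interp} and conclude with~\eqref{eq:path}.
\end{proof}

\section{Critical points of index one} \label{sec:index}

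For a smooth function~$V$ on~$M$, of arbitrary sign, let
$$
q_V(\varphi) = \int_M |\nabla \varphi|^2 - V \varphi^2.
$$
We recall Hersch's argument~\cite{her70}, in the form commonly used for minimal surfaces of index one.

\begin{lemma} \label{lem:hersch}
If $M$ is a sphere and $q_V$ has index at most one, then $\int_M V \leq 8\pi$.
\end{lemma}

\begin{proof}
Let $\varphi_0>0$ be a first eigenfunction of $-\Delta-V$. The form~$q_V$ is nonnegative on the functions $L^2$-orthogonal to~$\varphi_0$. By the uniformization theorem and Hersch's balancing lemma, there is a conformal diffeomorphism $(x_1,x_2,x_3)$ from~$M$ onto the unit sphere of~$\R^3$ with $\int_M \varphi_0 \, x_i = 0$ for each~$i$. Since $\sum x_i^2=1$ and $\sum \int_M |\nabla x_i|^2 = 8\pi$, we get $0 \leq \sum q_V(x_i) = 8\pi - \int_M V$.
\end{proof}

Denote the derivative of the energy with respect to the parameter by
$$
\dot{E}_\eps(u) = \int_M \frac{1}{2} \, |\nabla u|^2 - \frac{1}{\eps^2} \, W(u).
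$$
The following estimate is the reason for our choice of potential.

\begin{proposition} \label{prop:index}
Let $M$ be a sphere and $u$ be a critical point of~$E_\eps$ of index at most one, with $|u|<R$. Then
$$
\dot{E}_\eps(u) \geq -4\pi - \frac{A}{2n\eps^2}.
$$
\end{proposition}

\begin{proof}
Consider the smooth functions
$$
G = f(u) \qquad \text{and} \qquad \xi = \frac{G^2}{\eps^2} - |\nabla u|^2.
$$
We have $0<G \leq 1$ and $\int_M \xi = -2 \dot{E}_\eps(u)$. In what follows, $f$ and its derivatives are evaluated at~$u$. Since $W'=ff'$, the equation~\eqref{eq:AC} gives
$$
\Delta G = f'' \, |\nabla u|^2 + \frac{f \, (f')^2}{\eps^2}.
$$
Using $W''=(f')^2+ff''$ and then~\eqref{eq:f}, we obtain
$$
G \left( -\Delta G + \frac{W''(u)}{\eps^2} \, G \right) = f f'' \left( \frac{f^2}{\eps^2} - |\nabla u|^2 \right) = - P(G) \, \xi.
$$
Set $V = P(G) \, \xi$. An integration by parts shows that
\begin{equation} \label{eq:ibp}
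\int_M |\nabla (G\varphi)|^2 = \int_M G^2 \, |\nabla \varphi|^2 - \varphi^2 \, G \, \Delta G
\end{equation}
for every $\varphi \in H^1(M)$. Therefore,
$$
\frac{1}{\eps} \, Q_u(G\varphi) = \int_M G^2 \, |\nabla \varphi|^2 - V \varphi^2 \leq q_V(\varphi).
$$
Multiplication by~$G$ is injective, so the index of~$q_V$ is at most the index of~$u$. By Lemma~\ref{lem:hersch}, we have $\int_M V \leq 8\pi$. On the other hand, \eqref{eq:P} yields
$$
\xi - V = (1-P(G)) \, \xi \leq (1-P(G)) \, \frac{G^2}{\eps^2} \leq \frac{1}{n\eps^2}.
$$
Thus $\int_M \xi \leq 8\pi + A/(n\eps^2)$, as required.
\end{proof}

\section{Variation of the mountain pass value} \label{sec:var}

The critical points given by Lemma~\ref{lem:mp} need not depend continuously on~$\eps$. To compute~$c'$, we use the \L ojasiewicz-Simon inequality~\cite[Theorem~3]{sim83}. Since $W$ is analytic on $(-R,R)$, it applies at every critical point~$u$ of~$E_\eps$ with $|u|<R$. It provides $\theta \in (0,\frac{1}{2})$ and $C>0$ such that
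\begin{equation} \label{eq:LS}
|E_\eps(v) - E_\eps(u)|^{1-\theta} \leq C \, \big\| -\eps \Delta v + \eps^{-1} W'(v) \big\|_{L^2}
\end{equation}
for all~$v$ in a $C^3$-neighborhood of~$u$. The metric is only required to be smooth.

\begin{proposition} \label{prop:var}
Let $M$ be a sphere. For $0<\eps_0<\eps_1$, we have
$$
c(\eps_0) \leq c(\eps_1) + 4\pi \eps_1 + \frac{A}{2n\eps_0}.
$$
\end{proposition}

\begin{proof}
As $c$ is locally Lipschitz, it is enough to show that
\begin{equation} \label{eq:der}
c'(\eps) \geq -4\pi - \frac{A}{2n\eps^2}
\end{equation}
at every point~$\eps$ where $c$ is differentiable, and to integrate.

Let $\tau_j \to \eps$ with $\tau_j \neq \eps$, and let $u_j$ be a critical point of~$E_{\tau_j}$ given by Lemma~\ref{lem:mp}. The functions~$u_j$ are uniformly bounded. By elliptic estimates, after passing to a subsequence, they converge smoothly to a critical point~$u$ of~$E_\eps$. We have $E_\eps(u) = \lim c(\tau_j) = c(\eps)>0$, hence $|u|<R$.

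The equation satisfied by~$u_j$ shows that
$$
-\eps \Delta u_j + \frac{1}{\eps} \, W'(u_j) = \left( \frac{1}{\eps} - \frac{\eps}{\tau_j^2} \right) W'(u_j) = O(|\tau_j-\eps|)
$$
uniformly on~$M$. From~\eqref{eq:LS}, we deduce that $E_\eps(u_j) - E_\eps(u) = o(|\tau_j-\eps|)$. Consequently,
\begin{align*}
\frac{c(\tau_j)-c(\eps)}{\tau_j-\eps} & = \frac{E_{\tau_j}(u_j) - E_\eps(u_j)}{\tau_j-\eps} + o(1) \\
& = \int_M \left( \frac{1}{2} \, |\nabla u_j|^2 - \frac{W(u_j)}{\eps \, \tau_j} \right) + o(1) \; = \; \dot{E}_{\tau_j}(u_j) + o(1).
\end{align*}
We apply Proposition~\ref{prop:index} to~$u_j$ and pass to the limit to get~\eqref{eq:der}.
\end{proof}

\section{The diastolic inequality on the sphere} \label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Assume first that the metric is smooth, and let $\eps_1 = \sqrt{A/(8\pi)}$. By~\eqref{eq:const} and Proposition~\ref{prop:var},
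\begin{equation} \label{eq:final}
c(\eps_0) \leq \frac{A}{2\eps_1} + 4\pi\eps_1 + \frac{A}{2n\eps_0} = \sqrt{8\pi A} + \frac{A}{2n\eps_0}
\end{equation}
for every $\eps_0<\eps_1$ and every~$n$.

Fix $K>\sqrt{8\pi A}$, $\delta>0$ and $b \in (0,R_\infty)$. Choose $\eps_0$ smaller than~$\eps_1$ and than the number~$\eps_*$ of Proposition~\ref{prop:compare}. This choice does not depend on~$n$, so we can take $n$ large enough for \eqref{eq:final} to give $c(\eps_0)<K$. Then $\dias_{\ZZ}(S^2) \leq K/\sigma_b + \delta$. Now let $K \to \sqrt{8\pi A}$, $\delta \to 0$ and $b \to R_\infty$. By~\eqref{eq:I}, the number~$\sigma_b$ tends to~$\sqrt{\pi}$, and we obtain
$$
\dias_{\ZZ}(S^2) \leq \sqrt{8A}.
$$
The bound on the shortest closed geodesic follows from~\eqref{eq:scg}.

Suppose now that $g$ has conical singularities. Near each of them, it can be written $e^{2\phi}(dr^2 + a^2 r^2 d\vartheta^2)$ with $a>0$ and $\phi$ continuous. Take $(r\cos\vartheta, r\sin\vartheta)$ as a chart. There is then a smooth metric~$h$ on~$S^2$ such that $C^{-1} h \leq g \leq h$ for some constant~$C$. Let $\chi:S^2 \to [0,1]$ be a smooth function equal to one near the singularities. The metric $g' = (1-\chi) \, g + \chi \, h$ is smooth, satisfies $g' \geq g$, and defines the same flat topology as~$g$. Hence,
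$$
\dias_{\ZZ}(S^2,g)^2 \leq \dias_{\ZZ}(S^2,g')^2 \leq 8 \, \area(S^2,g').
$$
When the support of~$\chi$ shrinks to the singular set, the area of~$g'$ tends to the area of~$g$.
\end{proof}

\begin{remark} \label{rem:gap}
The optimal constant in~\eqref{eq:cro}, as well as in its diastolic version, thus lies between $2\sqrt{3}$ and~$8$. The number~$4\pi$ in Proposition~\ref{prop:index} cannot be lowered. Indeed, on the round sphere of area~$8\pi\eps^2$, the critical point $u=0$ has index one and $\dot{E}_\eps(0) = -4\pi$. Our argument allows for this worst case at every scale $\eps<\eps_1$ on a single surface, and we do not expect the constant~$8$ to be optimal.
\end{remark}

\section{Some generalizations} \label{sec:gen}

The topology of the sphere and the value of the index entered our estimates only through Lemma~\ref{lem:hersch}. Here is the general form of that lemma. The reduction to nonnegative potentials is an idea of A.~Grigor'yan, N.~Nadirashvili and Y.~Sire~\cite{GNS16}. We include a proof in order to keep track of the constant.

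\begin{lemma} \label{lem:GNS}
If $q_V$ has index at most $p \geq 1$, then $\int_M V \leq \Lambda_p(M)$.
\end{lemma}

\begin{proof}
We can assume that $\int_M V>0$. Let $m$ be a positive integer with $\int_M V > A/(m+1)$. The functional
$$
J(v) = q_V(v) + \frac{1}{m+1} \int_M v^{2m+2}
$$
is coercive and weakly lower semicontinuous on~$H^1(M)$, and $J(|v|)=J(v)$. So it has a minimizer $v \geq 0$, which is nonzero because $J(1)<0$. This minimizer solves
$$
-\Delta v - V v = - v^{2m+1}.
$$
Hence it is smooth and positive. Evaluating the equation at a maximum point, we see that $\kappa = \max v^2$ is at most $(\max V)^{1/m}$. The conformal metric $g' = v^{2m+2} g$ satisfies
$$
\area(M,g') = -q_V(v) \geq -J(v) \geq -J(1) = \int_M V - \frac{A}{m+1}.
$$
As in~\eqref{eq:ibp}, we have
$$
q_V(v\varphi) = \int_M v^2 \, |\nabla \varphi|^2 - v^{2m+2} \varphi^2 \leq \kappa \int_M |\nabla \varphi|^2 - \int_M v^{2m+2} \varphi^2.
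$$
The form on the right therefore has index at most~$p$. By the conformal invariance of the Dirichlet integral, this means that $\lambda_p(M,g') \geq 1/\kappa$. Thus,
$$
\int_M V - \frac{A}{m+1} \leq \area(M,g') \leq (\max V)^{1/m} \, \Lambda_p(M).
$$
It remains to let $m$ go to infinity.
\end{proof}

We will also use two results of P.~Gaspar and M.~Guaraco \cite[Theorems 3.3 and~6.1]{GG18}, in the formulation of \cite[Theorem~1.1 and Section~2.4]{dey22}. For surfaces, see \cite[Sections 2.3 and~2.4]{CM23}. Let $U \geq 0$ be a smooth even potential whose only critical points are a local maximum at~$0$ and two nondegenerate zeros~$\pm a$. The usual normalization $a=1$ is obtained by rescaling~$u$. Let $E^U_\eps$ be the corresponding energy, and set
$$
c_p^U(\eps) = \inf_h \, \max_{y \in S^p} E^U_\eps(h(y)),
$$
where $h$ ranges over the odd continuous maps from~$S^p$ to $H^1(M) \setminus \{0\}$. Then the following holds.

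\begin{enumerate}
\item[(G1)] If $c_p^U(\eps) < E^U_\eps(0)$, there is a critical point of~$E^U_\eps$ of energy $c_p^U(\eps)$ and of index at most~$p$.
\item[(G2)] We have $\displaystyle \omega_p(M) \int_{-a}^a \sqrt{2U} \leq \liminf_{\eps \to 0} c_p^U(\eps)$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{theo:p}]
Write $\Lambda_p$ for $\Lambda_p(M)$. With Lemma~\ref{lem:GNS} in place of Lemma~\ref{lem:hersch}, the proof of Proposition~\ref{prop:index} gives
\begin{equation} \label{eq:indexp}
\dot{E}_\eps(u) \geq -\frac{\Lambda_p}{2} - \frac{A}{2n\eps^2}
\end{equation}
for every critical point of index at most~$p$ with $|u|<R$. For $p=1$ and $M$ orientable, the arguments of Sections \ref{sec:var} and~\ref{sec:proof}, with $\Lambda_1$ instead of~$8\pi$, yield $\dias_{\ZZ}(M)^2 \leq \Lambda_1 A/\pi$. The bound $\Lambda_1 \leq 8\pi \lfloor (k+3)/2 \rfloor$ is the Yang-Yau inequality~\cite{YY80}, in the form given in~\cite{EI84}.

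Let us turn to the $p$-widths and write $c_p=c_p^W$. Small spheres centered at the origin of~$H^1(M)$ show that
$$
c_p(\eps) \leq E_\eps(0) = \frac{A}{2\eps},
$$
and that this inequality is strict if the critical point~$0$ has index greater than~$p$. Together with~(G1), this proves that $c_p(\eps)$ is always attained at a critical point of index at most~$p$. The image of an odd map on~$S^p$ contains a function of mean zero. So $c_p$ is positive and locally Lipschitz, as in Lemma~\ref{lem:mp}. The proof of Proposition~\ref{prop:var} now applies to~$c_p$, with the estimate~\eqref{eq:indexp}. Taking $\eps_1=\sqrt{A/\Lambda_p}$, we get
\begin{equation} \label{eq:cp}
c_p(\eps) \leq \sqrt{\Lambda_p A} + \frac{A}{2n\eps} \qquad \text{for } \eps<\eps_1.
\end{equation}

Fix $b \in (0,R_\infty)$ and let $U$ be a potential as above, with wells at~$\pm b$, equal to $\frac{1}{2}(I-I(b))^2$ on $[-b,b]$. It does not depend on~$n$, and $U \leq W$ on $[-b,b]$ by Lemma~\ref{lem:f}. The truncation $Tu = \max\{-b,\min\{u,b\}\}$ is an odd continuous map of $H^1(M) \setminus \{0\}$ into itself, with $E^U_\eps(Tu) \leq E_\eps(u)$. Thus $c_p^U \leq c_p$ for every~$n$. Letting $n \to \infty$ in~\eqref{eq:cp}, we find $c_p^U(\eps) \leq \sqrt{\Lambda_p A}$ for all $\eps<\eps_1$. By~(G2),
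$$
\omega_p(M) \int_{-b}^b \big( I-I(b) \big) \leq \sqrt{\Lambda_p A}.
$$
The integral tends to~$\sqrt{\pi}$ as $b \to R_\infty$, which gives the first inequality of the theorem. Finally, $\Lambda_p(S^2)=8\pi p$ by a theorem of M.~Karpukhin, N.~Nadirashvili, A.~Penskoi and I.~Polterovich~\cite{KNPP21}.
\end{proof}

\section{Finsler metrics} \label{sec:finsler}

The Holmes-Thompson area of a Finsler surface is $1/\pi$ times the symplectic volume of its bundle of unit codisks $K_x \subset T_x^*M$. Riemannian inequalities pass to reversible Finsler metrics by a standard comparison with ellipses, used for instance in~\cite{bal15}.

\begin{corollary}
Every reversible Finsler metric~$F$ on the two-sphere satisfies
$$
\area(S^2,F) \geq \frac{1}{4\pi} \, \dias_{\ZZ}(S^2,F)^2
$$
for the Holmes-Thompson area.
\end{corollary}

\begin{proof}
Let $L_x$ be the ellipse of least area containing~$K_x$. It is centered at the origin and, being unique, depends continuously on~$x$. Choose linear coordinates in which $L_x$ is the unit disk. By John's theorem, the contact points $e^{i\vartheta}$ support a probability measure for which $e^{2i\vartheta}$ has mean zero. Hence, the arcs of the unit circle free of contact points have length at most~$\pi/2$. Since $\sin \alpha \geq 2\alpha/\pi$ on $[0,\pi/2]$, the convex hull of the contact points has area at least~$2$. So the area of~$L_x$ is at most $\pi/2$ times the area of~$K_x$.

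The ellipses~$L_x$ are thus the unit codisks of a continuous Riemannian metric~$g$ with $|\cdot|_g \geq F$ and $\area(S^2,g) \leq \frac{\pi}{2} \area(S^2,F)$. We conclude by applying Theorem~\ref{theo:main} to smooth metrics which approximate~$g$ uniformly from above.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABHS} A.~Abbondandolo, B.~Bramham, U.~Hryniewicz, P.~Salom\~ao, \emph{A systolic inequality for geodesic flows on the two-sphere}, Math. Ann. 367 (2017).

\bibitem{alm62} F.~Almgren, \emph{The homotopy groups of the integral cycle groups}, Topology 1 (1962).

\bibitem{BL96} D.~Bakry, M.~Ledoux, \emph{L\'evy-Gromov's isoperimetric inequality for an infinite dimensional diffusion generator}, Invent. Math. 123 (1996).

\bibitem{bal} F.~Balacheff, \emph{A local optimal diastolic inequality on the two-sphere}, J. Topol. Anal. 2 (2010).

\bibitem{bal15} F.~Balacheff, \emph{Measurements of Riemannian two-disks and two-spheres}, Pacific J. Math. 275 (2015).

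\bibitem{BS} F.~Balacheff, S.~Sabourau, \emph{Diastolic and isoperimetric inequalities on surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

\bibitem{bob97} S.~Bobkov, \emph{An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space}, Ann. Probab. 25 (1997).

\bibitem{CC92} E.~Calabi, J.~Cao, \emph{Simple closed geodesics on convex surfaces}, J. Differential Geom. 36 (1992).

\bibitem{CM23} O.~Chodosh, C.~Mantoulidis, \emph{The $p$-widths of a surface}, Publ. Math. IH\'ES 137 (2023).

\bibitem{cro88} C.~Croke, \emph{Area and the length of the shortest closed geodesic}, J. Differential Geom. 27 (1988).

\bibitem{dey22} A.~Dey, \emph{A comparison of the Almgren-Pitts and the Allen-Cahn min-max theory}, Geom. Funct. Anal. 32 (2022).

\bibitem{EI84} A.~El Soufi, S.~Ilias, \emph{Le volume conforme et ses applications d'apr\`es Li et Yau}, S\'eminaire de Th\'eorie Spectrale et G\'eom\'etrie, Grenoble, 1983--1984.

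\bibitem{GG18} P.~Gaspar, M.~Guaraco, \emph{The Allen-Cahn equation on closed manifolds}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem{gho93} N.~Ghoussoub, \emph{Duality and perturbation methods in critical point theory}, Cambridge Univ. Press, 1993.

\bibitem{GL17} P.~Glynn-Adey, Y.~Liokumovich, \emph{Width, Ricci curvature, and minimal hypersurfaces}, J. Differential Geom. 105 (2017).

\bibitem{GNS16} A.~Grigor'yan, N.~Nadirashvili, Y.~Sire, \emph{A lower bound for the number of negative eigenvalues of Schr\"odinger operators}, J. Differential Geom. 102 (2016).

\bibitem{gua18} M.~Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. 108 (2018).

\bibitem{her70} J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris 270 (1970).

\bibitem{KNPP21} M.~Karpukhin, N.~Nadirashvili, A.~Penskoi, I.~Polterovich, \emph{An isoperimetric inequality for Laplace eigenvalues on the sphere}, J. Differential Geom. 118 (2021).

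\bibitem{LS88} A.~Lazer, S.~Solimini, \emph{Nontrivial solutions of operator equations and Morse indices of critical points of min-max type}, Nonlinear Anal. 12 (1988).

\bibitem{lio14} Y.~Liokumovich, \emph{Slicing a $2$-sphere}, J. Topol. Anal. 6 (2014).

\bibitem{lio16} Y.~Liokumovich, \emph{Families of short cycles on Riemannian surfaces}, Duke Math. J. 165 (2016).

\bibitem{LMN18} Y.~Liokumovich, F.~Marques, A.~Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. 187 (2018).

\bibitem{man21} C.~Mantoulidis, \emph{Allen-Cahn min-max on surfaces}, J. Differential Geom. 117 (2021).

\bibitem{MN12} F.~Marques, A.~Neves, \emph{Rigidity of min-max minimal spheres in three-manifolds}, Duke Math. J. 161 (2012).

\bibitem{mod87} L.~Modica, \emph{The gradient theory of phase transitions and the minimal interface criterion}, Arch. Rational Mech. Anal. 98 (1987).

\bibitem{NR02} A.~Nabutovsky, R.~Rotman, \emph{The length of the shortest closed geodesic on a $2$-dimensional sphere}, Int. Math. Res. Not. (2002).

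\bibitem{pit74} J.~Pitts, \emph{Regularity and singularity of one dimensional stationary integral varifolds on manifolds arising from variational methods in the large}, Symposia Mathematica XIV, Academic Press, 1974.

\bibitem{rot06} R.~Rotman, \emph{The length of a shortest closed geodesic and the area of a $2$-dimensional sphere}, Proc. Amer. Math. Soc. 134 (2006).

\bibitem{sab04} S.~Sabourau, \emph{Filling radius and short closed geodesics of the $2$-sphere}, Bull. Soc. Math. France 132 (2004).

\bibitem{sab10} S.~Sabourau, \emph{Local extremality of the Calabi-Croke sphere for the length of the shortest closed geodesic}, J. Lond. Math. Soc. 82 (2010); arXiv:0907.2223.

\bibitem{sim83} L.~Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\bibitem{str88} M.~Struwe, \emph{The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. 160 (1988).

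\bibitem{wan21} Z.~Wang, \emph{Conformal upper bounds for the volume spectrum}, Geom. Funct. Anal. 31 (2021).

\bibitem{YY80} P.~Yang, S.-T.~Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa 7 (1980).

\end{thebibliography}

\end{document}
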